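\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Arbitrary systems in moderately many variables]{The heuristic upper bound for arbitrary systems of Diophantine equations in moderately many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\rk}{rk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
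\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\theoremstyle{definition}
\newtheorem*{notation*}{Notation}

\begin{document}
\maketitle

\section{Introduction}

For a set $X\subset\CC^n$ and $B\geq 3$, put
\[
N(X,B):=\#\{x\in X\cap\ZZ^n;\ |x|\leq B\},
\]
where $|\cdot|$ is the maximum norm. If $X$ is the zero set of a system $\f=(f_1,\dotsc,f_r)$ of integer polynomials of degrees $d_1,\dotsc,d_r\geq2$, we also write $N(\f,B)$. An algebraic set of bounded degree satisfies the trivial bound $N(X,B)\ll B^{\dim X}$, in which each independent equation saves one power of $B$. Heuristically the $i$th equation should save $d_i$ powers, giving $N(\f,B)\ll B^{n-\cD}$ with $\cD=\sum d_i$.

The circle method confirms this for sufficiently non-singular systems in many variables. For forms of equal degree $d$, Birch \cite{Birch} needs the locus where the Jacobian matrix drops rank to have codimension greater than $2^{d-1}(d-1)r(r+1)$. Differing degrees were treated by Schmidt \cite{Schmidt} and by Browning and Heath-Brown \cite{BHB}; see also Yeon \cite{Yeon}. Rydin Myerson \cite{RM1,RM2} obtained the range $n>d2^dr+r$, for systems in general position if $d\geq4$. For one form, Diao and Wurzinger \cite{DW} have recently reached $(d-\sqrt d+O(1))2^d$ variables. In the opposite direction, the dimension growth estimates of Salberger \cite{Salberger} and others, surveyed in \cite{BPW}, allow arbitrary singularities, but improve on the trivial bound by only one power of $B$.

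Marmon \cite{Marmon} proved a result between these extremes. Call $\f$ \emph{non-singular at infinity} if its leading forms $\mathbf F=(F_1,\dotsc,F_r)$ define a non-singular subscheme of codimension $r$ in $\mathbb P^{n-1}$. Put $D=\max d_i$ and
\[
\cD'=\cD-\#\{i;\ d_i<D\},\qquad
\Delta=\sum_{d_i<D}(d_i-2+2^{1-d_i})+\sum_{d_i=D}(D-1).
\]
For such a system, with $D\geq4$ and $n>2^{D-2}\Delta$, he showed that
\begin{equation}\label{eq:marmon}
N(\f,B)\ll_{n,D}B^{n-\cD'(1-\eta)}(\log\Vert\mathbf F\Vert)^{\cD},\qquad
\eta=\frac{2^{D-2}\Delta}{n+2^{D-2}\Delta-1},
\end{equation}
where $\Vert\mathbf F\Vert$ is the height. If $d_i\geq d\geq4$ for all $i$, he also obtained the bound that \eqref{eq:marmon} gives for $r$ polynomials of degree $d$. He raised the problem of replacing $\cD'$ by $\cD$.

We shall replace $\cD'$ by $\cD$, remove $\eta$ and the dependence on the height, and dispense with the hypotheses of non-singularity and complete intersection. We begin with the statement in Marmon's setting. Throughout, $C$ denotes a constant depending only on $n$.

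\begin{thm}\label{thm:smooth}
Let $\f$ be non-singular at infinity, let $2\leq k\leq D$, and put $\cD_k=\sum_i\min\{d_i,k\}$.
\begin{itemize}
\item[(i)] If $n\geq2^{k^2+10k}r$, then
\[
N(\f,B)\ll_{n,D}B^{n-\cD_k}(\log B)^C.
\]
When $d_i\geq k$ for all $i$, it suffices that $n\geq2^{9k}r$.
\item[(ii)] If $n\geq2^{k+4}\cD_k$, then $N(\f,B)\ll_{n,D}B^{n-\cD_k(1-2^{k+3}r/n)}$.
\end{itemize}
\end{thm}

For $k=D$, part (i) has the heuristic exponent. If $d_i\geq d$ for all $i$, part (ii) with $k=d$ divides Marmon's $\eta$ by a factor of order $d$. For large $d$ it improves his bound in his whole range, if one takes $k=d-6$ at the lower end. When $d$ and $n/r$ are both small, his constants remain better.

For a general algebraic set, the degrees of the defining equations do not determine the saving. What matters is how many equations survive on sets of small codimension and low degree. For $x\in X$ and $j\geq1$, we define
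\[
\rho_j(X,x;c):=\min_W\big(\dim_xW-\dim_x(X\cap W)\big).
\]
Here $W$ runs over the algebraic subsets of $\CC^n$ that contain $x$, are defined by polynomials of degree less than $j$, and have local dimension $\dim_xW\geq n-c$. Thus $\rho_1$ is the codimension of $X$ at $x$. One may think of $\rho_j$ as the number of equations that are really of degree at least $j$. Our main result is that the saving is at least $\rho_1+\dotsb+\rho_k$.

\begin{thm}\label{thm:main}
Let $X\subset\CC^n$ be any algebraic set defined by polynomials of degree at most $D$. Let $k\geq2$, let $r=r_1\geq\dotsb\geq r_k\geq1$ be integers with sum $s$, and put
\[
X(c):=\{x\in X;\ \rho_j(X,x;c)\geq r_j\text{ for }1\leq j\leq k\}.
\]
\begin{itemize}
\item[(i)] If $c\geq2^{k^2+10k}r$, or if $r_k=r$ and $c\geq2^{9k}r$, then
\[
N(X(c),B)\ll_{n,D}B^{n-s}(\log B)^C.
\]
\item[(ii)] If $c\geq2^{k+4}s$, then $N(X(c),B)\ll_{n,D}B^{n-s(1-2^{k+3}r/c)}$.
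\end{itemize}
\end{thm}

The thresholds for $c$ grow linearly with $r$ and are independent of $n$ and $D$.

\begin{rem*}
Suppose that $\f$ is non-singular at infinity, $c\geq r$, and $n$ is large compared with $k(c+r)$. Lemmas \ref{lem:converse} and \ref{lem:smooth} show that $\rho_j\geq\#\{i;\ d_i\geq j\}$ for $j\leq k$, outside a set of dimension less than $n-\cD_k$. These numbers add up to $\cD_k$. By the pigeonhole principle, some fibre of $\f$ has $\gg_\f B^{n-\cD}$ integer points with $|x|\leq B$. Hence the exponent $n-s$ is best possible for every choice of $r_1,\dotsc,r_k$, once $n$ is large.
\end{rem*}

Here is an application to sets that may be singular in codimension one and need not be complete intersections.

\begin{cor}\label{cor:pullback}
Let $\f=(f_1,\dotsc,f_t)$ be non-singular at infinity, with all degrees between $k\geq2$ and $D$. Let $\Gamma\subset\CC^t$ be any algebraic set of codimension $r\geq1$ defined by polynomials of degree at most $D$. If $n\geq2^{11k}t$, then
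\[
N(\f^{-1}(\Gamma),B)\ll_{n,D}B^{n-kr}(\log B)^C.
\]
\end{cor}

We turn to the method. Its input is the Taylor expansion of the equations at a solution, rather than their leading forms.

\begin{notation*}
For a form $G$ over a field $K$, let $\rk G$ be the codimension of $\{\nabla G=0\}$ in $\overline K^n$. Thus $\rk0=0$, and a non-zero linear form has rank $\infty$. For a polynomial $g$, let $g_x^{[j]}(v)$ be the part of degree $j$ of $g(x+v)$. Given $r_1,\dotsc,r_k$ as above, a system $\g=(g_1,\dotsc,g_r)$ is \emph{$R$-regular at $x$} if, for each $1\leq j\leq k$, every non-trivial $\overline K$-linear combination of $g_{1,x}^{[j]},\dotsc,g_{r_j,x}^{[j]}$ has rank greater than $R$. We put $k_i=\#\{j;\ r_j\geq i\}$, so that $\sum k_i=s$.
\end{notation*}

A geometric argument will produce regular systems from lower bounds for the $\rho_j$. The arithmetic part of the paper is the following estimate, in which the degrees and coefficients of the $g_i$ are unrestricted.

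\begin{prop}\label{prop:heart}
Let $p$ be a prime with $\log B\leq p\leq(\log B)^2$. Let $\g\in\ZZ[x_1,\dotsc,x_n]^r$ be a system whose reduction modulo $p$ is $R$-regular at $0$. Let $Z$ be the set of its zeros in $p\ZZ^n$.
\begin{itemize}
\item[(i)] If $R\geq2^{k^2+9k}r$, or if $r_k=r$ and $R\geq2^{7k+3}r$, then $N(Z,B)\ll_np^CB^{n-s}$.
\item[(ii)] If $0<\delta\leq\frac12$ and $R\geq6\cdot2^ks/\delta$, then $N(Z,B)\ll_np^CB^{n-s+\delta r}$.
\end{itemize}
\end{prop}

Like Marmon, we use Heath-Brown's $q$-analogue of van der Corput differencing \cite{HB}, but our moduli are powers of one small prime. This gives (ii). For (i) we keep the congruences as weights during the differencing, as in the work of Green and Tao \cite{GT}. We then apply a relative form of Rydin Myerson's repulsion principle \cite{RM1}, one degree at a time.

Section \ref{sec:prelim} contains the geometry and some analytic tools. Proposition \ref{prop:heart} is proved in Section \ref{sec:heart}, and the theorems in Section \ref{sec:main}.

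\section{Preliminary considerations}\label{sec:prelim}

By semicontinuity of dimension, $\rk G\leq R$ is a closed condition over $\ZZ$ on the coefficients of $G$. Eliminating the coefficients of the linear combinations, we obtain finitely many integer polynomials in the coefficients of the forms $g_{i,x}^{[j]}$, with the following property. Over any field, $\g$ is $R$-regular at $x$ if and only if one of them is non-zero. We call these the \emph{test polynomials}.

Our first lemma converts Taylor forms of small rank into excess intersections. It is a higher order version of the classical argument for projective duality and the linearity of contact loci (\emph{cf.} \cite{GH}).

\begin{lemma}\label{lem:excess}
Let $V\subset\CC^n$ be an irreducible variety of codimension $q$. Let $\f=(f_1,\dotsc,f_q)$ be complex polynomials that vanish on $V$ and have independent gradients at its general point. Let $j\geq2$ and
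\[
\Sigma_x=\{\lambda\in\CC^q;\ \rk(\lambda\cdot\f_x^{[j]})\leq R\}.
\]
Then $\rho_j(V,x;R+q)\leq q-\dim\Sigma_x$ for general $x\in V$.
\end{lemma}

\begin{proof}
Let $\epsilon$ be the general value of $\dim\Sigma_x$. Choose a smooth irreducible locally closed set $\Sigma$ of pairs $\sigma=(x,\lambda)$, with $\lambda\in\Sigma_x$, that dominates $V$ and has dimension $n-q+\epsilon$. We may assume that the $\nabla f_i(x)$ are independent everywhere on $\Sigma$. Put
\[
\mathbf T(x,y)=\sum_{i<j}\f_x^{[i]}(y-x),\qquad G(\sigma,y)=\lambda\cdot\mathbf T(x,y).
\]
Differentiating with respect to $x$ gives a telescoping sum, so that
\begin{equation}\label{eq:telescope}
\nabla_xG=\big(\nabla(\lambda\cdot\f_x^{[j]})\big)(y-x),\qquad\nabla_\lambda G=\mathbf T(x,y).
\end{equation}
Let $\cW\subset\Sigma\times\CC^n$ be the closed set where the differential of $G$ along $\Sigma$ vanishes. Each fibre $\cW_\sigma$ is defined by polynomials of degree less than $j$. Let $\Sigma'\subset\cW$ be the section $y=x$.

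The first expression in \eqref{eq:telescope} vanishes on a family of cones with vertex $x$ and dimension at least $n-R$. Some component of this family dominates $\Sigma$ and has dimension at least $\dim\Sigma+n-R$. It is stable under dilation of $y-x$, and so contains $\Sigma'$. Imposing the $q$ equations $\mathbf T=0$, which hold on $\Sigma'$, we obtain a subset of $\cW$. Hence, if $\cW_0$ has maximal dimension among the components of $\cW$ that contain $\Sigma'$, then
\[
\omega:=\dim\cW_0-\dim\Sigma\geq n-R-q.
\]
For general $\sigma$ we have $\dim_x\cW_\sigma=\omega$.

Define $\pi:\cW_0\to\CC^{2n}$ by $\pi(\sigma,y)=(y,\xi)$, where $\xi=\nabla_yG$. On the smooth locus of $\cW_0$ we have $dG=\xi\cdot dy$. The symplectic form $\sum d\xi_i\wedge dy_i$ therefore pulls back to zero. By generic smoothness the image of $\pi$ is isotropic at its general point, so it has dimension at most $n$. On $\Sigma'$ the map is $(x,\lambda)\mapsto(x,\sum\lambda_i\nabla f_i(x))$, which is injective.

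Let $\cY$ be a component of $\pi^{-1}(\overline{\pi(\Sigma')})$ that contains $\Sigma'$. For a dominant morphism of varieties, a component of the preimage of a subvariety that dominates this subvariety has at most the same codimension \cite[\S I.8, Thm.~2]{Mumford}. Thus $\cY$ has codimension at most $n-\dim\Sigma=q-\epsilon$ in $\cW_0$. Since $y\in V$ on $\cY$, it follows that
\[
\dim_x(V\cap\cW_\sigma)\geq\dim_x\cY_\sigma\geq\omega-(q-\epsilon).
\]
Taking $W=\cW_\sigma$ for general $\sigma$ completes the proof.
\end{proof}

There is a converse, which we need only for Corollary \ref{cor:pullback} and the remark preceding it.

\begin{lemma}\label{lem:converse}
Let $j\geq2$ and $x\in X$, and let $g_1,\dotsc,g_r$ vanish on $X$. If every non-trivial combination of the $g_{i,x}^{[j]}$ has rank greater than $2j(c+r)$, then $\rho_j(X,x;c)\geq r$.
\end{lemma}

\begin{proof}
Suppose that $W$ violates the conclusion, with $\dim_xW=n-c'$. Passing to general linear combinations of its equations, we may assume that $W$ is defined by $c'$ polynomials. The set $W\cap\{\g=0\}$ has dimension $n-c'-r'$ at $x$, with $r'<r$. Let $Y$ be a component of this dimension through $x$. After a general linear change of the $g_i$, it is a component of $H^{-1}(0)$, where $H:\CC^n\to\CC^{c'+r'}$ consists of the equations of $W$ and $g_1,\dotsc,g_{r'}$. As $g_r\neq0$ vanishes on $Y$, we have $c'+r'\geq1$.

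For a general line $L$ through $0$, the variety $Y$ is a divisor in a component of $H^{-1}(L)$. Near a general point above $Y$, the normalization of that component is smooth, and the map to $L$ is a power of a local coordinate $z$. Hence, near a general $y\in Y$, there is a holomorphic family of graphs $Y_z=\{(u,\phi_z(u))\}$ such that $Y_0$ is open in $Y$, while $Y_z$ is open in a smooth fibre $\{H=t_z\}$ for small $z\neq0$.

The function $F_z=g_r-g_r(u,\phi_z(u))$ vanishes on $Y_z$ and tends to $g_r$ as $z\to0$. Choose $y_z\in Y_z$ tending to $y$. Near $y_z$ we can write $F_z=\sum a_i(H_i-t_{z,i})$ with holomorphic $a_i$. Compare Taylor forms of degree $j$ at $y_z$, recalling that the equations of $W$ have degree less than $j$. For suitable scalars $b_i$, the form $F_z^{[j]}-\sum_{i\leq r'}b_ig_i^{[j]}$ is then a sum of at most $j(c+r)$ products of two forms of positive degree. So its rank is at most $2j(c+r)$. Normalizing $(1,b_1,\dotsc,b_{r'})$ and passing to a limit, we get a non-trivial combination of the $g_{i,y}^{[j]}$ of rank at most $2j(c+r)$. This is a closed condition on $y$, so it also holds at $x$, a contradiction.
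\end{proof}

Until the end of Section \ref{sec:heart} we are in the situation of Proposition \ref{prop:heart}, with $B$ large. Regularity forces $R<n$, so $k$, $r$ and $1/\delta$ are bounded in terms of $n$. We write $A\lesssim A'$ for $|A|\ll_np^CA'$, and $e(z)=\exp(2\pi iz)$. The next lemma is a standard one (\emph{cf.} \cite[Lemma 2.1]{Marmon}).

\begin{lemma}\label{lem:derivative}
Let $G$ be a form of degree $2\leq j\leq k$ over $\FF_p$ with $\rk G>\tau+\tau'$, where $\tau,\tau'\geq0$. Then there are $O(p^{n-\tau'})$ vectors $u\in\FF_p^n$ with $\rk(u\cdot\nabla G)\leq\tau$.
\end{lemma}

\begin{proof}
Since $p>k$, the cone $\{(u,v);\ \nabla^2G(v)u=0\}$ meets the diagonal in $\{\nabla G=0\}$. Its dimension is therefore at most $2n-\rk G$. The vectors $u$ in question lie in an algebraic set of bounded degree, over which the fibres have dimension at least $n-\tau$. That set has dimension less than $n-\tau'$.
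\end{proof}

A random vector $y$ in $\ZZ^n$ or $p\ZZ^n$ is \emph{Gaussian of width $Y$} if its probability function is proportional to $\exp(-\pi\Vert y-y_0\Vert^2/Y^2)$, with the Euclidean norm. It is \emph{centred} if $y_0=0$. By Poisson summation, if $Y\gg p^{N+1}$ then $y$ is equidistributed in the available classes modulo $p^N$, up to a factor $1+O(\exp(-\gamma p^2))$ with $\gamma\gg1$. Since $p\geq\log B$, this error is smaller than any power of $B$. All functions that we average are bounded by $B^{O(1)}$, so we shall suppress such errors.

We perform differencing as follows. Let $x\in p\ZZ^n$ be Gaussian of width $Y\gg p^{a+1}$, where $a\geq1$. Let $x+p^ay$ be a copy of $x$ that is conditionally independent of $x$ given its class modulo $p^a$. We have
\begin{equation}\label{eq:parallelogram}
\Vert x-x_0\Vert^2+\Vert x+p^ay-x_0\Vert^2=2\Vert x+\tfrac12p^ay-x_0\Vert^2+\tfrac12p^{2a}\Vert y\Vert^2.
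\end{equation}
Thus $y\in\ZZ^n$ is a centred Gaussian of width $\sqrt2Y/p^a$. Given $y$, the vector $x$ is Gaussian of width $Y/\sqrt2$.

Since $p$ is small, Lemma \ref{lem:derivative} alone saves little. The next lemma applies it at many scales, in the spirit of the broad--narrow argument of Bourgain and Guth \cite{BG}. Recall that if a summable function on $\ZZ^n$ is positive definite, then its sum over a coset of a subgroup of finite index is at most, in modulus, its sum over the subgroup.

\begin{lemma}\label{lem:scales}
Let $y\in\ZZ^n$ be a centred Gaussian of width $\gg p^v$, with probability function $\gamma$, where $0\leq v\ll p$ is an integer. Suppose that $\phi\ll1$ and that $\gamma\phi$ is positive definite. Then, for any $U\subset\FF_p^n$,
\[
\EE\,\phi(y)\lesssim(\#U/p^n)^v+\sup\{|\phi(p^iu)|;\ 0\leq i<v,\ u\in\ZZ^n,\ u\bmod p\notin U\}.
\]
\end{lemma}

\begin{proof}
Let $A$ be the supremum, and let $S_i\geq0$ be the sum of $\gamma\phi$ over $p^i\ZZ^n$. Splitting into cosets of $p^{i+1}\ZZ^n$ gives $S_i\leq O(p^{-in}A)+\#U\cdot S_{i+1}$ for $i<v$. We iterate this and use $S_v\ll p^{-vn}$.
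\end{proof}

\section{Proof of Proposition \ref{prop:heart}}\label{sec:heart}

Let $w$ be the least integer with $p^{2(k+1)w}\geq B$, and put $b=2(k+1)w$. Then $p^b\lesssim B$ and $b\ll p$. If $x\in p\ZZ^n$ is a centred Gaussian of width $p^b$, then
\begin{equation}\label{eq:probability}
N(Z,B)\lesssim B^n\Pr(\g(x)=0).
\end{equation}
In this section all Taylor forms are taken at $0$ and reduced modulo $p$.

We start with part (ii). Put $\theta=2^{-1/2}$, and for $j\geq2$ let
\[
\tau_j=(1-\theta)\theta^{j-2}R,\qquad v_j=\lceil(1-\theta)\theta^{j-2}\delta b\rceil.
\]

\begin{lemma}\label{lem:vdc}
Let $1\leq l\leq k$, and let $g$ be an integer polynomial with $\rk g^{[j]}>\tau_2+\dotsb+\tau_j$ for $1\leq j\leq l$. Suppose that
\[
2\leq N\leq l(b-1)-v_2-\dotsb-v_l.
\]
Then every Gaussian $x\in p\ZZ^n$ of width $\asymp p^b$ satisfies
\[
\EE\,e(g(x)/p^N)\lesssim p^{-R\delta b/(6\cdot2^l)}.
\]
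\end{lemma}

\begin{proof}
If $N\leq b-1$, the mean is a complete sum. It vanishes because $\nabla g(x)\not\equiv0\pmod p$, as one sees by translating $x$ by multiples of $p^{N-1}$. This covers $l=1$.

Now let $N\geq b$ and argue by induction on $l$. We difference modulo $p^a$, where $a=b-1-v_l$. By Cauchy's inequality,
\[
|\EE\,e(g(x)/p^N)|^2\leq\EE\,\phi(y),\qquad
\phi(y)=\EE\Big(e\Big(\frac{g(x+p^ay)-g(x)}{p^N}\Big)\,\Big|\,y\Big).
\]
Here $\gamma\phi$ is an autocorrelation, hence positive definite. Let $U$ be the set of $u\in\FF_p^n$ with $\rk(u\cdot\nabla g^{[j]})\leq\tau_2+\dotsb+\tau_{j-1}$ for some $2\leq j\leq l$. As $\tau_l\geq1$ and $p$ is large, Lemma \ref{lem:derivative} gives $\#U/p^n\leq p^{-0.99\tau_l}$. Since $3.96(1-\theta)^2>1/3$, we get
\[
(\#U/p^n)^{v_l}\leq p^{-R\delta b/(3\cdot2^l)}.
\]
If $i<v_l$ and $u\bmod p\notin U$, then $p^{-a-i}(g(x+p^{a+i}u)-g(x))$ is an integer polynomial congruent to $u\cdot\nabla g$ modulo $p$. It satisfies the hypotheses with $l-1$ and $N-a-i$ in place of $l$ and $N$. Thus $\phi(p^iu)\lesssim p^{-R\delta b/(3\cdot2^l)}$, and Lemma \ref{lem:scales} completes the induction.
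\end{proof}

Put $N_i=k_i(b-2)-\lceil\delta b\rceil$. Detecting the congruences $p^{N_i}\mid g_i(x)$ by characters gives
\[
\Pr(\g(x)=0)\leq p^{-\sum N_i}\sum_\alpha\EE\,e(\alpha\cdot\g(x)),
\]
where $\alpha_i$ runs over $p^{-N_i}\ZZ/\ZZ$. There are $p^r$ vectors $\alpha$ of order at most $p$. Any other one is $\lambda/p^N$ with $N\geq2$ and $p\nmid\lambda$. Let $l$ be the least $k_i$ for which $p\nmid\lambda_i$. Then Lemma \ref{lem:vdc} applies to $\lambda\cdot\g$ and bounds the term by $\lesssim p^{-sb}$. There are at most $p^{sb}$ terms, so $\Pr(\g(x)=0)\lesssim B^{-s+\delta r}$. By \eqref{eq:probability}, this proves (ii).

\medskip
We turn to part (i). From now on
\[
\beta=2w,\qquad a=k\beta,\qquad P=p^a,\qquad\text{so that }b=a+\beta.
\]
We define random vectors $y_1,y_2,\dotsc$ recursively. Let $\cC_m$ be the $\sigma$-algebra generated by $x\bmod P$ and $y_1,\dotsc,y_m$. Let $x+Py_{m+1}$ be a conditionally independent copy of $x$ given $\cC_m$. Only $m\ll1$ will occur. By \eqref{eq:parallelogram}, $y_1,\dotsc,y_m$ are independent centred Gaussians of widths $\asymp p^\beta$. Given these, $x$ is Gaussian of width $\asymp p^b$.

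Let $I_m$ be the set of pairs $\iota=(i,S)$ with $1\leq i\leq r$, $S\subset\{1,\dotsc,m\}$ and $\#S\leq k_i$. The \emph{level} of $\iota$ is $\ell_\iota=k_i-\#S$. If $\iota\in I_m$ has positive level, write $\iota^+=(i,S\cup\{m+1\})$. Starting from $g_{(i,\emptyset)}=g_i$, we define integer polynomials in $x,y_1,y_2,\dotsc$ by
\[
g_\iota(x+Py_{m+1})=g_\iota(x)+Pg_{\iota^+}(x).
\]
Then
\[
g_\iota\equiv\Phi_\iota:=\Big(\prod_{\mu\in S}y_\mu\cdot\nabla\Big)g_i(x)\pmod P.
\]
We now write $\g$ and $\Phi$ for the families indexed by $I_m$.

A \emph{frequency} is a vector $\alpha\in(\QQ/\ZZ)^{I_m}$ with $P^{\ell_\iota+1}\alpha_\iota=0$ for all $\iota$. We extend it by zero to $I_{m+1}$ when necessary. Let $\partial\alpha$ be the frequency on $I_{m+1}$ that has the entry $P\alpha_\iota$ at $\iota^+$ and vanishes on $I_m$. Then
\begin{equation}\label{eq:partial}
e\big(\alpha\cdot\g(x+Py_{m+1})\big)=e\big((\alpha+\partial\alpha)\cdot\g(x)\big).
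\end{equation}

For $\bN\in\ZZ_{\geq0}^{I_m}$, put $|\bN|_1=\sum N_\iota$, and let $\bN\wedge a$ have entries $\min\{N_\iota,a\}$. Let $\nu_\bN=p^{|\bN|_1}$ if $p^{N_\iota}\mid g_\iota$ for all $\iota$, and $\nu_\bN=0$ otherwise. Thus $\nu_\bN$ is the sum of $e(\alpha\cdot\g)$ over all $\alpha$ with $p^{N_\iota}\alpha_\iota=0$. Put
\[
L_\iota=\ell_\iota a+w,\qquad M_\iota=\ell_\iota a+k_i\beta\leq(\ell_\iota+1)a.
\]
For integers $0\leq j\leq k$ and $0\leq h\leq w$, we call $\bN$ \emph{$(j,h)$-admissible} if
\[
L_\iota\leq N_\iota\leq M_\iota-h\ \text{ for all }\iota,\qquad N_\iota=L_\iota\ \text{ whenever }\ell_\iota>j.
\]
Extend such an $\bN$ to $I_{m+1}$ by putting $N_{\iota^+}=N_\iota-a$. The resulting vector $\bN^+$ is again $(j,h)$-admissible, and
\begin{equation}\label{eq:double}
\nu_\bN(x)\,\nu_\bN(x+Py_{m+1})=p^{|\bN\wedge a|_1}\nu_{\bN^+}(x).
\end{equation}

We shall find numbers $\sigma_m\lesssim1$ and prove, by induction on $j$, estimates of the form
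\begin{equation}\label{eq:goal}
\EE\,\nu_\bN-\sigma_m\lesssim p^{-Th}\qquad\text{for all $h$ and all $(j,h)$-admissible $\bN$ on $I_m$.}
\end{equation}
The vector $(k_1b,\dotsc,k_rb)$ on $I_0$ is $(k,0)$-admissible. So the case $j=k$, $m=0$ gives $\Pr(\g(x)=0)\lesssim p^{-sb}$, which proves (i).

Put $m_0=k+1$ if $r_k=r$, and $m_0=k(k+3)/2$ otherwise. Put also
\[
Q=2^{m_0}r,\qquad t=R/k^2,\qquad T_0=t/(2^{k+1}k^2).
\]
Then $\#I_m\leq Q$ for $m\leq m_0$. Since $2k^4(2k+1)\leq2^{4k}$, the hypothesis on $R$ gives
\begin{equation}\label{eq:numerical}
T_0\geq
\begin{cases}
2^{k+2}(2k+1)Q&\text{if }r_k=r,\\
2^{m_0+k}(2k+1)Q&\text{otherwise.}
\end{cases}
\end{equation}
Regularity enters only through the following lemma.

\begin{lemma}\label{lem:degenerate}
Let $\lambda\in\ZZ^{I_m}$ be non-zero modulo $p$, with $p\mid\lambda_\iota$ whenever $\ell_\iota=0$. Let $1\leq N\leq2a$, and let $y_1,\dotsc,y_m$ be any independent centred Gaussians.
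\begin{itemize}
\item[(a)] If their widths are $\gg p^{N/k}$, then for each $x\in p\ZZ^n$ we have
\[
\Pr\big(p^N\mid\nabla_x(\lambda\cdot\Phi)\big)\lesssim p^{-tN}.
\]
\item[(b)] If their widths are $\gg p^{N/(2k)}$, and $x$ is independent of them and uniform in $p\ZZ^n/p^N\ZZ^n$, then $\EE\,e(\lambda\cdot\g/p^N)\lesssim p^{-tN/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Choose $S$ maximal under inclusion such that $p\nmid\lambda_{(i,S)}$ for some $i$, and fix $y_\mu$ for $\mu\notin S$. The congruence is affine linear in each remaining variable. A centred Gaussian gives a coset at most the mass of the subgroup. Treating the variables in turn, we may therefore replace $\nabla_x(\lambda\cdot\Phi)$ by its part $\Psi$ that is linear in every $y_\mu$ with $\mu\in S$. By maximality,
\[
\Psi\equiv\nabla\Big(\prod_{\mu\in S}y_\mu\cdot\nabla\Big)G\pmod p,\qquad G=\sum_i\lambda_{(i,S)}g_i^{[j]},\quad j=\#S+1.
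\]
Only indices with $k_i\geq j$ contribute to $G$, so $\rk G>R$.

Put $v=\lfloor N/k\rfloor$. It suffices to show that $\Pr(p^{N'}\mid\Psi)\lesssim p^{-Rv/k}$ whenever $\Psi$ is an integral multilinear map related in this way to a form $G$ of degree $j\leq k$, with $\rk G>(j-1)R/(k-1)$ and $N'>(j-1)v$. For $j=1$ the probability is $0$. For $j\geq2$, let $\phi(y)$ be the conditional probability given that the first variable equals $y$. This is an average of indicator functions of subgroups, so $\gamma\phi$ is positive definite. Let $U$ consist of those $u$ with $\rk(u\cdot\nabla G)\leq(j-2)R/(k-1)$. Lemma \ref{lem:derivative} gives $\#U/p^n\leq p^{-R/k}$. The claim now follows from Lemma \ref{lem:scales} and induction on $j$.

(b) Translating $x$ by multiples of $p^{\lceil N/2\rceil}$ bounds the mean by the probability that $p^{\lfloor N/2\rfloor}\mid\nabla_x(\lambda\cdot\g)$. Here $\g$ may be replaced by $\Phi$, and (a) applies.
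\end{proof}

Next we treat moduli dividing $P$, for which the congruences are multilinear. The argument is a variant of Davenport's shrinking method \cite[Ch.~12]{Davenport}.

\begin{lemma}\label{lem:multilinear}
For each $m\leq m_0$ there is $\sigma_m\lesssim1$ such that every $(k,h)$-admissible $\bN$ on $I_m$ satisfies
\[
\EE\,\nu_{\bN\wedge a}-\sigma_m\lesssim p^{-th/(4k^2)}.
\]
\end{lemma}

\begin{proof}
Let $\bK$ have entries at most $a$. Write $\cN(\bY,\bK)$ for the mean of $\nu_\bK$ when $x$ is uniform in $p\ZZ^n/P\ZZ^n$ and the $y_\mu$ are independent centred Gaussians of widths $Y_\mu\gg p$. We allow $\bY=\infty$, meaning that the $y_\mu$ are uniform modulo $P$. Put $\sigma_m=\cN(\infty,(w,\dotsc,w))$. We shall use freely that $t\geq4(k+1)Q$, and that there are at most $p^{QN}$ frequencies of order $p^N$.

When $\bY=\infty$, a frequency $\lambda/p^N$ of order $p^N$ contributes $\lesssim p^{-tN/2}$. Indeed, if $p\nmid\lambda_{(i,S)}$ for some non-empty $S$, we average over $y_\mu$ for some $\mu\in S$. Since
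\begin{equation}\label{eq:gradient}
\nabla_{y_\mu}\Phi_{(i,S)}=\nabla_x\Phi_{(i,S\setminus\{\mu\})},
\end{equation}
Lemma \ref{lem:degenerate}(a) applies. Otherwise Lemma \ref{lem:degenerate}(b) applies. Summing over frequencies gives $\sigma_m\lesssim1$ and
\begin{equation}\label{eq:haar}
\cN(\infty,\bK)-\sigma_m\lesssim p^{-tv/4}\qquad\text{if }v\leq w\text{ and all }K_\iota\geq v.
\end{equation}

Now fix all variables except $y_\mu$. By Poisson summation, the product of the factors of $\nu_\bK$ with $\mu\in S$ has mean
\begin{equation}\label{eq:poisson}
\kappa\sum_{\xi\in\Lambda}\exp(-\pi Y_\mu^2\Vert\xi\Vert^2).
\end{equation}
Here $\Lambda/\ZZ^n$ is the image, and $\kappa$ the order of the kernel, of the homomorphism $\alpha\mapsto\nabla_{y_\mu}(\alpha\cdot\Phi)$ on $\prod_{\iota:\,\mu\in S}p^{-K_\iota}\ZZ/\ZZ$. It follows that $\cN$ is non-increasing in each $Y_\mu$, and non-decreasing in each $K_\iota$ with $S\neq\emptyset$. In particular $\EE\,\nu_{\bN\wedge a}\geq\cN(\infty,\bN\wedge a)$, and \eqref{eq:haar} gives the required lower bound.

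For the upper bound, let $\bY$ be the actual widths of the $y_\mu$, and put $h'=\lfloor h/k\rfloor$ and $v_0=\beta-h'\geq w$. For $1\leq v\leq v_0$, let $\bK(v)$ have entries $k_iv$ at level $0$ and $kv$ at positive levels, and put
\[
\cM(v)=\cN(p^{v-v_0}\bY,\bK(v)).
\]
The widths here are $\asymp p^{v+h'}$. The entries of $\bN\wedge a$ at level $0$ are at most $k_iv_0$, and by monotonicity we may raise them to this value. Lowering the other entries from $a$ to $kv_0$ then removes only frequencies whose order exceeds $p^{kv_0}$ and is attained at positive levels alone. So Lemma \ref{lem:degenerate}(b) gives
\[
\EE\,\nu_{\bN\wedge a}\leq\cM(v_0)+O(p^{C-tw/4}).
\]

We claim that, for $2\leq v\leq v_0$,
\begin{equation}\label{eq:shrink}
\cM(v)\leq\cM(v-1)+O(p^{C-tv/4}).
\end{equation}
For $\mu=1,\dotsc,m$ in turn, divide the width of $y_\mu$ by $p$, and subtract $1$ from the entries of level $0$ with $\mu\in S$. The new lattice in \eqref{eq:poisson} contains $p\Lambda$, so the sum over $\xi$ does not decrease. The number $\kappa$ is unchanged unless the old kernel contains an element of order at least $p^v$, and hence one of order exactly $p^v$. By \eqref{eq:gradient} and Lemma \ref{lem:degenerate}(a), this event has probability $\lesssim p^{(Q-t)v}$. The function being averaged is at most $p^{kQv}$, so the contribution of this event is acceptable. After these $m$ steps the entries of level $0$ are $k_i(v-1)$. We lower the others to $k(v-1)$ by Lemma \ref{lem:degenerate}(b), as before. This proves \eqref{eq:shrink}.

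We iterate \eqref{eq:shrink} down to $v=\max\{1,\lfloor h/k^2\rfloor\}$. If $h<k^2$, the bound $\cM(1)\lesssim1$ suffices. Otherwise the entries of $\bK(v)$ are at most $h'$, while the widths are $\gg p^{h'+1}$. Then $\cM(v)=\cN(\infty,\bK(v))$, and \eqref{eq:haar} completes the proof.
\end{proof}

We can now start the induction.

\begin{lemma}\label{lem:base}
The estimate \eqref{eq:goal} holds for $j=0$ and $m\leq m_0$, with $T=T_0$.
\end{lemma}

\begin{proof}
The difference $\nu_\bN-\nu_{\bN\wedge a}$ is a sum of at most $p^{3k^2Qw}$ terms $e(\alpha\cdot\g)$, where $\alpha$ has order $p^N$ with $a<N\leq ka+w$. Choose $0\leq l\leq k-1$ with $w<N-la\leq a+w$. By \eqref{eq:partial} and Cauchy's inequality,
\[
|\EE\,e(\alpha\cdot\g)|^{2^l}\leq|\EE\,e(\partial^l\alpha\cdot\g)|.
\]
The frequency $\partial^l\alpha$ has order $p^{N-la}$. Its entries of level $0$ have smaller order, namely at most $p^a$ if $l=0$ and at most $p^w$ if $l\geq1$. Given the $y_\mu$, the vector $x$ is equidistributed modulo $p^{a+w}$. Hence Lemma \ref{lem:degenerate}(b) gives $\EE\,e(\alpha\cdot\g)\lesssim p^{-tw/2^k}$. Since $T_0\geq3Q$, the total is $\lesssim p^{-tw/2^{k+1}}$. It remains to apply Lemma \ref{lem:multilinear}.
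\end{proof}

\begin{lemma}\label{lem:step}
Let $j\geq1$, $m+j+1\leq m_0$ and $T\geq2^{j+2}(2k+1)Q$. Suppose that \eqref{eq:goal} holds with exponent $T$ for $j-1$ on $I_{m'}$, for every $m'\leq m+j+1$. Then it holds with exponent $T/2^{j+2}$ for $j$ on $I_m$.
\end{lemma}

\begin{proof}
For an admissible vector $\bK$ and a frequency $\alpha$ on $I_{m'}$, put
\[
u_\bK(\alpha)=\EE\big(\nu_\bK\,e(\alpha\cdot\g)\mid\cC_{m'}\big).
\]
By \eqref{eq:partial} and \eqref{eq:double},
\begin{equation}\label{eq:product}
u_\bK(\alpha)\overline{u_\bK(\alpha')}=p^{|\bK\wedge a|_1}\,\EE\big(u_{\bK^+}(\alpha-\alpha'+\partial\alpha)\mid\cC_{m'}\big).
\end{equation}
All the $u_\bK(\alpha)$ vanish outside the event $\nu_{\bK\wedge a}\neq0$, which belongs to $\cC_{m'}$. By Lemma \ref{lem:multilinear} this event has probability $\lesssim p^{-|\bK\wedge a|_1}$. Cauchy's inequality therefore gives
\begin{equation}\label{eq:cauchy}
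\begin{split}
\big(\EE\max|u_\bK(\alpha)u_\bK(\alpha')|^{1/2}\big)^2
&\lesssim p^{-|\bK\wedge a|_1}\,\EE\max|u_\bK(\alpha)u_\bK(\alpha')|\\
&\leq\EE\max|u_{\bK^+}(\alpha-\alpha'+\partial\alpha)|,
\end{split}
\end{equation}
where the maximum is over any fixed set of pairs. An empty maximum is $0$.

We first bound single frequencies. Let $\bK$ be $(j-1,h)$-admissible on $I_{m'}$, and let $1\leq l\leq j$ with $m'+l\leq m+j+1$. Let $\cF_l(\bK)$ be the set of frequencies that vanish at levels above $l$, satisfy $p^{M_\iota-h}\alpha_\iota=0$ for every $\iota$ of level $l$, and satisfy $p^{K_\iota}\alpha_\iota\neq0$ for some $\iota$ of level $l$. We claim that
\begin{equation}\label{eq:single}
\EE\max_{\alpha\in\cF_l(\bK)}|u_\bK(\alpha)|\lesssim p^{-Th/2^l}.
\end{equation}
For $l\geq2$ we have $\partial\cF_l(\bK)\subset\cF_{l-1}(\bK^+)$. So \eqref{eq:cauchy} with $\alpha=\alpha'$ reduces the claim to $l=1$.

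For $l=1$, the entries of level $0$ contribute a $\cC_{m'}$-measurable factor of modulus $1$, and may be discarded. Hence $\max|u_\bK(\alpha)|^2\leq\sum_\zeta|u_\bK(\zeta)|^2$, where $\zeta$ runs over the non-zero elements of
\[
\prod_{\ell_\iota=1}p^{h-M_\iota}\ZZ/p^{-K_\iota}\ZZ.
\]
By \eqref{eq:product},
\[
p^{-|\bK\wedge a|_1}\,\EE\sum_\zeta|u_\bK(\zeta)|^2=\EE\,\nu_{\bK^+}\sum_\zeta e(\partial\zeta\cdot\g)=\EE\,\nu_{\bK^*}-\EE\,\nu_{\bK^+}.
\]
Here $\bK^*$ is obtained from $\bK^+$ by raising the entry at each new index $\iota^+$ of level $0$ to $M_{\iota^+}-h$. Both vectors are $(j-1,h)$-admissible, so the difference is $\lesssim p^{-Th}$. The first line of \eqref{eq:cauchy} now gives \eqref{eq:single}.

Now let $\bN$ be $(j,h_0)$-admissible on $I_m$. For $h_0\leq h\leq w$, let $\bK_h$ have entries $L_\iota$ at levels $\geq j$, and $\min\{N_\iota,M_\iota-h\}$ at lower levels. This vector is $(j-1,h)$-admissible. Put $u=u_{\bK_{h_0}}$ and
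\[
G_h=\prod_{\ell_\iota=j}p^{-\min\{N_\iota,M_\iota-h\}}\ZZ/p^{-L_\iota}\ZZ,\qquad G=G_{h_0}.
\]
Then $u$ is well defined on $G$, and
\begin{equation}\label{eq:expand}
\EE\,\nu_\bN=\EE\,\nu_{\bK_{h_0}}+\EE\sum_{\alpha\in G\setminus\{0\}}u(\alpha).
\end{equation}
By hypothesis the first term is $\sigma_m+O(p^{C-Th_0})$. By \eqref{eq:single}, the maximum $\Pi$ of $|u|$ on $G\setminus\{0\}$ satisfies $\EE\,\Pi\lesssim p^{-Th_0/2^j}$.

We next show that large values of $u$ repel each other. Put
\[
\Pi_h=\max\{|u(\alpha)u(\alpha')|^{1/2};\ \alpha,\alpha'\in G,\ \alpha-\alpha'\in G_h\setminus\{0\}\}.
\]
We have $u(\alpha)=\sum_\zeta u_{\bK_h}(\alpha+\zeta)$, where $\zeta$ now runs over a fixed set of at most $p^{Qh}$ frequencies supported at levels below $j$. If $\alpha-\alpha'\in G_h\setminus\{0\}$, then
\[
(\alpha+\zeta)-(\alpha'+\zeta')+\partial(\alpha+\zeta)\in\cF_j(\bK_h^+),
\]
because its part of level $j$ is $\alpha-\alpha'$. So \eqref{eq:cauchy} and \eqref{eq:single} give
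\[
\EE\,\Pi_h\lesssim p^{Qh-Th/2^{j+1}}.
\]

Finally, arrange the numbers $|u(\alpha)|$, for $\alpha\in G\setminus\{0\}$, in decreasing order. Since $[G:G_h]\leq p^{Qh}$, any $p^{Qh}+1$ elements of $G$ include two that are congruent modulo $G_h$. So all terms after the first $p^{Qh}$ are at most $\Pi_h$. As $\#G\leq p^{2kQw}$, we obtain
\[
\sum_{\alpha\neq0}|u(\alpha)|\leq p^{Qh_0}\Pi+\sum_{h=h_0}^wp^{2kQ(h+1)}\Pi_h.
\]
Since $(2k+1)Q\leq T/2^{j+2}$, the mean of the right hand side is $\lesssim p^{-Th_0/2^{j+2}}$. Inserting this in \eqref{eq:expand} proves the lemma.
\end{proof}

If $r_k<r$, we start from Lemma \ref{lem:base} and apply Lemma \ref{lem:step} for $j=1,\dotsc,k$. This uses up $\sum_j(j+1)=m_0$ values of $m$ and divides the exponent by $2^{m_0+k}$, which \eqref{eq:numerical} allows.

If $r_k=r$, every index in $I_0$ has level $k$. In the proof of Lemma \ref{lem:step} with $j=k$ and $m=0$, we then have $\bK_h=(L_\iota)$. So all the vectors to which the hypothesis is applied are $(0,h)$-admissible, and Lemma \ref{lem:base} suffices for this single step.

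In both cases we obtain \eqref{eq:goal} for $j=k$ and $m=0$. The proof of Proposition \ref{prop:heart} is complete.

\section{Proof of the main results}\label{sec:main}

Let $c$ be as in Theorem \ref{thm:main}. We may assume that $c\leq n$, since otherwise the choice $W=\{x\}$ shows that $X(c)$ is empty. In case (i), let $R=2^{7k+3}r$ if $r_k=r$, and $R=2^{k^2+9k}r$ otherwise. In case (ii), let $R=7c/8$. In every case
\begin{equation}\label{eq:room}
R+3s\leq c.
\end{equation}
Write $E(B)$ for the bound asserted in Theorem \ref{thm:main}. We first pass from one residue class to all regular zeros, uniformly in the coefficients.

\begin{lemma}\label{lem:regular}
Let $\g$ be a system of $r$ complex polynomials of degree at most $D$. It has $O_{n,D}(E(B))$ zeros $x\in\ZZ^n$ with $|x|\leq B$ at which it is $R$-regular.
\end{lemma}

\begin{proof}
Consider the vector space of all systems of degree at most $D$ that vanish at these zeros. By Cramer's rule it has a basis with integer coefficients of size $B^{O(1)}$. For each of the zeros $x$, some test polynomial at $x$ is non-zero for $\g$. Its degree is bounded, so it is also non-zero for some combination $\g'$ of the basis with bounded integer coefficients. Its value is then a non-zero integer of size $B^{O(1)}$. For large $B$, Chebyshev's estimates give a prime $p$ between $\log2B$ and $(\log2B)^2$ that does not divide this integer. Thus $\g'$ is $R$-regular at $x$ modulo $p$.

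There are $O((\log B)^{2n+2})$ possibilities for $\g'$, $p$ and $x\bmod p$. For each of them, we translate one of the zeros to the origin and apply Proposition \ref{prop:heart} with $2B$ in place of $B$. In case (ii) we take $\delta=\frac67\cdot2^{k+3}s/c$, which leaves room to absorb the logarithms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Local dimension is a constructible function in algebraic families. By Chevalley's theorem, $X(c)$ is therefore a union of $O_{n,D}(1)$ irreducible locally closed sets, defined by polynomials of degree $O_{n,D}(1)$. We show by induction on the dimension that $N(U,B)\ll E(B)$ for every such subset $U$ of $X(c)$.

Let $V\subset X$ be the closure of $U$, and let $q$ be its codimension. Then $q\geq r$, by the condition on $\rho_1$. If $q\geq s$, the trivial bound suffices, so assume that $q<s$. Using general projections of $V$ onto hypersurfaces, choose $f_1,\dotsc,f_q$ of bounded degree as in Lemma \ref{lem:excess}. For $x\in U$, \eqref{eq:room} gives
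\[
\rho_j(V,x;R+q)\geq\rho_j(X,x;c)\geq r_j.
\]
Fix a general $x\in U$. For each $2\leq j\leq k$, Lemma \ref{lem:excess} shows that the corresponding cone $\Sigma_x$ has dimension at most $q-r_j$. General vectors $\lambda_1,\dotsc,\lambda_r\in\CC^q$ are independent, and the span of the first $r_j$ of them meets this cone only in $0$. Hence the system $g_i=\lambda_i\cdot\f$, which vanishes on $V$, is $R$-regular at $x$.

Lemma \ref{lem:regular} counts the points of $U$ at which $\g$ is $R$-regular. The other points form a proper closed subset of $U$ of bounded degree, to whose components the induction hypothesis applies.
\end{proof}

For systems that are non-singular at infinity, regularity can be checked directly. We order the polynomials by decreasing degree and take $r_j=\#\{i;\ d_i\geq j\}$.

\begin{lemma}\label{lem:smooth}
If $\f=(f_1,\dotsc,f_r)$ is non-singular at infinity and $R\geq0$, then $\f$ is $R$-regular outside an algebraic subset of $\CC^n$ of bounded degree and dimension at most $R+2r-2$.
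\end{lemma}

\begin{proof}
Let $f$ be a non-trivial combination of $f_1,\dotsc,f_{r_j}$. Its leading form $F$ is a non-trivial combination of the $F_i$ of some degree $d\geq j$. The form $F$ vanishes on the cone $\{\nabla F=0\}$. Intersecting this cone with $r-1$ suitable hypersurfaces $F_i=0$ leaves only the origin, by non-singularity. So the cone has dimension at most $r-1$.

The cone $\{(x,v);\ \nabla F_x^{[j]}(v)=0\}$ meets the diagonal in $\{\nabla F=0\}$, since $\nabla F_x^{[j]}(x)=\binom{d-1}{j-1}\nabla F(x)$. Its dimension is therefore at most $n+r-1$. Considering the points at infinity, we get the same bound for $\{(x,v);\ \nabla f_x^{[j]}(v)=0\}$. Thus the set of $x$ with $\rk f_x^{[j]}\leq R$ has dimension at most $R+r-1$. Letting $f$ vary in a projective space adds at most $r-1$ to the dimension. The test polynomials give the bound on the degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
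Here $s=\cD_k$. Take $c=n$. Lemma \ref{lem:regular} bounds the number of regular zeros. By Lemma \ref{lem:smooth} and \eqref{eq:room}, the others lie in a set of dimension at most $n-s$, for which the trivial bound suffices.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pullback}]
Put $X=\f^{-1}(\Gamma)$ and $c=2^{9k}r$. By Lemma \ref{lem:smooth}, $\f$ is $2k(c+t)$-regular outside a set of dimension at most $2k(c+t)+2t\leq n-kr$. That set contributes $O(B^{n-kr})$ points. Let $x\in X$ lie outside it, and let $W$ be as in the definition of $\rho_k(X,x;c)$. By Lemma \ref{lem:converse}, the fibre of $\f$ through $x$ meets $W$ in local dimension at most $\dim_xW-t$. Hence
\[
\dim_x(X\cap W)\leq\dim\Gamma+\dim_xW-t=\dim_xW-r.
\]
Thus $\rho_j(X,x;c)\geq r$ for all $j\leq k$, and Theorem \ref{thm:main}(i) applies.
\end{proof}

\section{Concluding remarks}

The exponent in Theorem \ref{thm:main}(i) is optimal, but the range is presumably far from it. One expects Theorem \ref{thm:smooth}(i) to hold as soon as $n$ exceeds a constant multiple of $\cD_k$. We have not proved this, nor any range that is polynomial in $k$. Each differencing step doubles the number of congruences, so exponential growth in $k$ seems inherent in the method. Over function fields, Hase-Liu \cite{HL} has obtained a quadratic range for smooth hypersurfaces, using bounds for complete exponential sums over the constant field.

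Two smaller losses also remain. The factor $2^{k^2}$ for unequal degrees arises because Lemma \ref{lem:step} treats one level at a time. The power of $\log B$ comes from the size of the auxiliary prime. We do not know whether either can be avoided in the generality of Theorem \ref{thm:main}.

\end{document}
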